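\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\NF}{NF}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Henselian rationality of immediate function fields of transcendence degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed real-valued field of characteristic $p$, we prove that every immediate function field of transcendence degree three lies in the henselization of a rational subfield. The prime $p$ is arbitrary. This extends a theorem of Kuhlmann and Temkin from curves to threefolds. As a corollary, ramification can be eliminated along any real valuation of rational rank one with algebraic residue field on a fourfold in characteristic $p$, after a finite extension of a subfield of transcendence degree one.
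\end{abstract}

\maketitle

\section{Introduction}

This note concerns the elimination of ramification in valued function fields. All absolute values are nonarchimedean and real-valued. An extension of valued fields is \emph{immediate} if it changes neither the value group nor the residue field. We write $\widehat F$ for the completion of $F$ and $F^h$ for its henselization, which is the separable closure of $F$ in $\widehat F$.

\begin{question}\label{Q:main}
Let $K$ be an algebraically closed valued field, and let $F/K$ be a finitely generated immediate extension of transcendence degree $n$. Is $F/K$ \emph{henselian rational}? That is, does it have a transcendence basis $t_1,\dots,t_n$ with $F\subseteq K(t_1,\dots,t_n)^h$?
\end{question}

This is the immediate case of a problem of Temkin \cite[\S 2.1]{temst}, who expects his uniformization theorem for valued function fields to hold in every transcendence degree, and describes the case $n>1$ as open. The obstacle is the defect: for an arbitrary transcendence basis, $F^h/K(t_1,\dots,t_n)^h$ is finite and immediate, but it need not be trivial. The answer is known to be affirmative:
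\begin{itemize}
\item in residue characteristic $0$, by Ostrowski's lemma;
\item for $n=1$, by Kuhlmann \cite{kuhlmann} and Temkin \cite{temst} (see \cite{dutta-ghosh} for recent work on more general ground fields);
\item for any $n$, if $F$ may be replaced by a finite extension \cite[Theorem~1.1]{kuhlmann}.
\end{itemize}

From now on $p$ is an arbitrary prime. Our main result answers Question~\ref{Q:main} for threefolds in characteristic $p$; the lower dimensions occur as steps in the proof.

\begin{theorem}\label{T:main}
Let $K$ be an algebraically closed valued field of characteristic $p$. Then every finitely generated immediate extension of $K$ of transcendence degree at most $3$ is henselian rational.
\end{theorem}

A threefold over a valuation ring has a four-dimensional total space, so this lies outside the range of the resolution theorem of Cossart and Piltant \cite{cossart-piltant}.

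The proof takes place in $L=\widehat F$. The case $[L:L^p]<p^n$ follows, for any $n$, from a lemma of Kedlaya and Temkin \cite{kedlaya-temkin} on completed differentials. In the remaining case we follow Temkin \cite{temkin-insep} in reducing to an equation $z^p=a$, where $a$ is a function on a disc over a field of smaller dimension. We then minimize, over all such discs, the order of $a$ modulo $p$-th powers. In dimension $2$ it suffices to shrink the disc and change its field of coefficients. In dimension $3$ one must also change its direction, and most of the work goes into showing that this is possible.

\begin{cor}\label{C:base}
Let $F/k$ be a finitely generated extension of valued fields of characteristic $p$, of transcendence degree at most $3$. Suppose that $|F^\times|/|k^\times|$ is torsion and the residue field extension is algebraic, and extend the absolute value to $\overline F$. Then $Fk'/k'$ is henselian rational for some finite extension $k'/k$.
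\end{cor}

For instance, $F$ may be the function field of a fourfold over a trivially valued field $k_0$, with a valuation of rational rank one whose residue field is algebraic over $k_0$; take $k=k_0(t)$ with $0<|t|<1$. Theorem~\ref{T:main} also has a geometric meaning. Let $K$ be complete, let $X$ be a threefold over $K$, and let $x$ be a point of its Berkovich analytification, over the generic point, whose completed residue field is immediate over $K$. By \cite[Theorem~3.4.1]{berkovich}, the theorem provides a rational map from $X$ to affine $3$-space which is a local isomorphism at $x$.

Several of our tools are classical. The split rulings below correspond to Kaplansky's pseudo-convergent sequences of transcendental type \cite{kaplansky}. The polynomials in Lemma~\ref{L:jump} are limit key polynomials in the sense of MacLane and Vaqui\'e \cite{vaquie}, and part (a) of that lemma is standard. The rest of that lemma comes from making Cohen's construction of coefficient fields \cite{cohen} quantitative. We do not settle Question~\ref{Q:main} for general $n\geq 4$ or in mixed characteristic.

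\section{Rulings and $p$-th powers}

In this section $K$ is a complete, nontrivially valued, algebraically closed field of characteristic $p$, and all ring homomorphisms are $K$-linear.

\begin{defn}
A \emph{field of dimension $n$} is a complete immediate extension $L/K$ which is finite over some $\widehat{K(t_1,\dots,t_n)}$ and satisfies $[L:L^p]=p^n$. (The inequality $\leq$ is automatic.) Finite extensions of $L$ again have dimension $n$, and their degrees are powers of $p$ by Ostrowski's lemma. For each $x\in L^\times$ there is $\gamma\in K$ with $|x-\gamma|<|x|$. In particular, closed $K$-subalgebras of $L$ are fields.

A \emph{ruling} of $L$ is a pair $(E,w)$ in which $E\subset L$ has dimension $n-1$ and $E[w]$ is dense in $L$. If one exists, $L$ is \emph{ruled}. The element $w$ is transcendental over $E$, and neither $\dist(w,E)$ nor $\dist(w,\overline E)$ is attained. We call $r=\dist(w,E)>0$ the \emph{radius} of the ruling, and we call the ruling \emph{split} if $r=\dist(w,\overline E)$. An element $\phi\in E$ is \emph{near} $w$ if $|w-\phi|$ is sufficiently close to $r$.
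\end{defn}

\begin{defn}\label{D:chart}
For a normed ring $A$, put $[f]=[f]_A=\dist(f,A^p)$, and write $f\equiv g$ if $f-g\in A^p$. For an index or multi-index $J$, put
\[
\|f\|_J=\begin{cases}[f]&\text{if $p$ divides every entry of $J$,}\\ |f|&\text{otherwise.}\end{cases}
\]
Let $f=\sum f_Jy^J$ lie in a Tate algebra $E\langle y_1,\dots,y_k\rangle$. The \emph{weight} of $y^J$ in $f$ is $\|f_J\|_J$. The largest weight equals $[f]$; if this is nonzero, the monomials achieving it are \emph{dominant}. For $k=1$, the \emph{slope} of $f$ is the largest degree of a dominant monomial, and the \emph{Weierstrass degree} is the largest $j$ with $|f_j|=|f|$. These are $-\infty$ when $[f]=0$ and when $f=0$, respectively.

A \emph{chart} of a field $L$ of dimension $n$ is a contractive homomorphism $E\langle y_1,\dots,y_k\rangle\to L$ with dense image, such that $E$ has dimension $n-k$ and $|y_i|_L<1$ for all $i$.
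\end{defn}

Let $(E,w)$ be a ruling. For $\phi\in E$ and $\gamma\in K$ with $|w-\phi|<|\gamma|$, the map $T\mapsto w$ gives a chart $E\langle (T-\phi)/\gamma\rangle$, which we call the \emph{disc} with center $\phi$ and radius $|\gamma|$. Every one-variable chart is a disc of some ruling. The discs of a ruling are nested, and we write $|f|_\eta$ and $[f]_\eta$ for the limits of $|f|$ and $[f]$ as the disc shrinks. Two facts will be used often.
\begin{enumerate}
\item[(D1)] Let $\kappa<1$. If on some disc all monomials of degree $\geq N$ have weight at most $\kappa[f]$, then the same holds on every smaller disc. In particular the slope cannot increase, and likewise for the Weierstrass degree.
\item[(D2)] If the ruling is split, then $|f|_\eta=|f(w)|$ and $[f]_\eta=[f(w)]_L$. Hence for $f\in E[T]$ there are $\gamma\in K$ and $\kappa<1$ such that $|f-\gamma|\leq\kappa|\gamma|$ on all small discs.
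\end{enumerate}
For (D1), the largest weight in degrees $\geq N$ is $\inf_{\deg g<N}[f-g]$, which is invariant under translation, while rescaling by $\gamma$ multiplies the weight in degree $j$ by $|\gamma|^j$. For (D2), any given element of $\overline E$ lies outside all small discs.

Call a $p$-basis $t_1,\dots,t_m$ of $E$ \emph{$C$-orthogonal} if $|t_i|=1$ for all $i$ and
\[
\max_\alpha|x_\alpha|^p\leq C\Bigl|\sum_{0\leq\alpha_i<p}x_\alpha^pt^\alpha\Bigr|\qquad(x_\alpha\in E).
\]
By equivalence of norms, any $p$-basis with $|t_i|=1$ is $C$-orthogonal for some $C$. Iterating the inequality, we see that for $q$ a power of $p$, every $x\in E$ has an expansion
\begin{equation}\label{eq:q}
x=\sum_{0\leq\alpha_i<q}x_\alpha^qt^\alpha,\qquad |x_\alpha|^q\leq C^q|x|.
\end{equation}

\begin{lemma}\label{L:basis}
Let $E$ be a field of dimension $m$, and put $A=E\langle y_1,\dots,y_k\rangle$ with $k\geq0$.
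\begin{enumerate}
\item[(a)] For each $C>1$ there is a $C$-orthogonal $p$-basis. Given $b\in E\setminus E^p$, we can arrange that $b\equiv\gamma t_1$ with $\gamma\in K$ (so that $|\gamma|\geq[b]$).
\item[(b)] The Hasse derivatives for a $C$-orthogonal $p$-basis satisfy $|\partial_\alpha x|\leq C^{p|\alpha|}|x|$. If $g_1,\dots,g_m\in A$ have norm less than $C^{-p}$, then $x\mapsto\sum_\alpha(\partial_\alpha x)g^\alpha$ extends to an isometric automorphism $\tau$ of $A$ fixing the $y_i$.
\item[(c)] If $b\in E$, $g\in A$ and $[g]<[b]$, then $\tau(b)\equiv b+g$ for some such $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M=E^p(t_1,\dots,t_{i-1})\neq E$ and let $C_0>1$. Take an element of $E\setminus M$ (namely $b$, if $i=1$), subtract a good approximation from $M$, and divide by a constant. This gives $t_i$ with $|t_i|=1$ and $|t_i-x|\geq\max(1,|x|)/C_0$ for all $x\in M$. A polynomial $h$ of degree $<p$ over $M$ splits over $M$, so $|h(t_i)|$ is at least $C_0^{1-p}$ times its Gauss norm. Taking $C_0$ close to $1$ proves (a).

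For $\alpha\neq0$, choose $q$ with $|\alpha|<q\leq p|\alpha|$. Then $\partial_\alpha$ is $E^q$-linear, so \eqref{eq:q} gives the bound in (b). The Taylor series therefore defines a homomorphism $\tau\colon A\to A$ with $|\tau f-f|\leq\kappa|f|$ for some $\kappa<1$. Such a map is isometric and bijective. For (c), we may assume $|g|<[b]$; take $C$ close to $1$, $g_1=g/\gamma$, and $g_i=0$ for $i>1$.
\end{proof}

We next improve a ruling $(E,w)$ which is not split. For $d\geq2$, let $r_d$ be the distance from $w$ to the set of elements of $\overline E$ of degree $<d$. Call $d$ a \emph{jump} if $|w-\theta|<r_d$ for some $\theta$ of degree $d$. The ruling is split if and only if it has no jumps.

Given a jump $d$ and such a $\theta$, let $P\in E[T]$ be the minimal polynomial of $\theta$, and put $E_1=E(\theta)$. For $b\in E_1$, let $\tilde b\in E[T]$ be the polynomial of degree $<d$ with $\tilde b(\theta)=b$. Let $|\cdot|_*$ be the Gauss norm on $E[T]$ with center $\theta$ and radius $r_d$, and put $\pi=|P|_*$. For the first jump we have $r_d=r$, so $|\cdot|_*=|\cdot|_\eta$ and $[\cdot]_*=[\cdot]_\eta$.

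\begin{lemma}\label{L:jump}
With this notation, the following statements hold.
\begin{enumerate}
\item[(a)] We have $|\tilde b(w)|=|b|$, $|P(w)|<\pi$, and $|\sum_j\tilde b_jP^j|_*=\max_j|b_j|\pi^j$.
\item[(b)] Let $\gamma\in K$ with $|P(w)|<\rho=|\gamma|<\pi$, and let $A_\rho$ be the completion of $E[T]$ for $|\sum\tilde b_jP^j|_\rho=\max|b_j|\rho^j$. There are a homomorphism $\sigma\colon E_1\to A_\rho$ and $\kappa<1$ with $|\sigma(b)-\tilde b|_\rho\leq\kappa|b|$ for all $b$. Via $\sigma$ we have $A_\rho=E_1\langle P/\gamma\rangle$ isometrically, and $A_\rho\to L$ is a chart.
\item[(c)] Let $f\in E[T]$ have degree $<Nd$. In the chart $A_\rho$, it has Weierstrass degree $<N$, and $|f|_\rho\geq(\rho/\pi)^N|f|_*$. If $p\mid N$, it also has slope $<N$, and $[f]_\rho\geq(\rho/\pi)^N[f]_*$.
\item[(d)] If $d$ is the last jump, the ruling defined by $A_\rho$ is split.
\end{enumerate}
\end{lemma}
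\begin{proof}
If $\beta$ has degree $<d$, then $|w-\beta|=|\theta-\beta|=|T-\beta|_*$. Hence $|\tilde b(w)|=|b|=|\tilde b|_*$. Since $|f(\theta)|\leq|f|_*$ for all $f$, the formula in (a) follows by repeated division by $P$. Finally, $|P(w)|<\pi$ because $|w-\theta|<r_d$.

By (a), $|\tilde b\tilde b'|_\rho\leq|\tilde b\tilde b'|_*=|b||b'|$, so $A_\rho$ is a Banach algebra. It embeds into $\varprojlim E[T]/(P^m)$. Choose a $C$-orthogonal $p$-basis $t_i$ of $E_1$ with $\kappa=C^p\rho/\pi<1$. By Cohen's theorem, this complete local ring has a coefficient field $\sigma(E_1)$ with $\sigma(t_i)=\tilde t_i$. If $b=\sum b_\alpha^qt^\alpha$ as in \eqref{eq:q}, then $\sigma(b)$ is congruent modulo $P^q$ to $\sum\tilde b_\alpha^q\prod_i\tilde t_i^{\alpha_i}$. In particular $\sigma$ is $K$-linear. Taking $j<q\leq pj$, we see from (a) that the coefficient of $P^j$ in $\sigma(b)$ has absolute value at most $C^{pj}\pi^{-j}|b|$ for $j\geq1$. This gives the estimate in (b). The induced map $E_1\langle y\rangle\to A_\rho$ differs from the isometric bijection $\sum b_jy^j\mapsto\sum\tilde b_j(P/\gamma)^j$ by a map of norm at most $\kappa$, so it is an isometric isomorphism.

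For (c), write $f=\sum_{j<N}\tilde b_jP^j$. This differs from $\sum_{j<N}\sigma(b_j)P^j$ by at most $\kappa|f|_\rho$, which gives the first assertion. Suppose $p\mid N$, and let $1<\lambda<\kappa^{-1}$. For $j=0,p,\dots,N-p$ in turn, subtract $\tilde h^pP^j$, where $|b_j-h^p|\leq\lambda[b_j]$. This changes only $b_j,\dots,b_{j+p-1}$. We may thus assume that $|b_j|\leq\lambda\|b_j\|_j$ for all $j$. Then $[f]_\rho\geq|f|_\rho/\lambda$, while monomials of degree $\geq N$ have weight at most $\kappa|f|_\rho$. This bounds the slope, and letting $\lambda\to1$ gives the last inequality.

For (d), choose elements $\beta_i$ of degree $d$ with $|w-\beta_i|\to\dist(w,\overline E)$. For each $f\in E[T]$ we eventually have $|f(\beta_i)|=|f(w)|$. Thus evaluation at $\beta_i$ is contractive on $A_\rho$ for large $i$, and $|f(\beta_i)|\to|f(w)|$ for $f\in A_\rho$. The $E$-linear isometry $b\mapsto\tilde b(\beta_i)$ maps $E_1$ onto $E(\beta_i)$, so by (b) the map $b\mapsto\sigma(b)(\beta_i)$ does too. Identify $E_1$ with its image in $L$, and put $y=P(w)$. We obtain $c_i\in E_1$ such that $|Q(c_i)|\to|Q(y)|$ for all polynomials $Q$ over $E_1$.

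Suppose that $|y-\theta'|<r'=\dist(y,E_1)$ for some $\theta'\in\overline{E_1}$, and let $Q$ be its minimal polynomial, of degree $e$. All conjugates of $\theta'$ have the same distance to each element of $E_1$, so they lie within $r'$ of $\theta'$. Hence $|Q(y)|<(r')^e\leq|Q(c_i)|$, a contradiction.
\end{proof}

\begin{defn}
Let $L$ be ruled and let $a\in L\setminus L^p$. Let $\nu(a)$ be the least multiple $\nu$ of $p$ such that $a$ is congruent to the image of an element of slope $<\nu+p$ in some one-variable chart. Write $a\sim a'$ if $[a-a']_L<[a]_L$. By Lemma~\ref{L:basis}(c) with $k=0$, the number $\nu(a)$ depends only on the $\sim$-class of $a$. It is finite because $E[w]$ is dense for any ruling.
\end{defn}

For a split ruling, (D2) shows that the slope of $f$ on small discs depends only on the $\sim$-class of $f(w)$. Suppose that $f\in E[T]$ has degree $\mu$ divisible by $p$, leading coefficient $t$, and slope $\mu$ on small discs. Writing $f^{[j]}$ for the Hasse derivatives, we then have
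\begin{equation}\label{eq:top}
[f(w)]_L=[t]r^\mu,\qquad \|f^{[j]}(\phi)\|_j\leq[t]\,|w-\phi|^{\mu-j}\quad\text{for $\phi$ near $w$.}
\end{equation}

\begin{lemma}\label{L:normal}
Let $L$ be ruled and let $a\in L\setminus L^p$.
\begin{enumerate}
\item[(a)] A function of slope $<p$ on a disc has slope $\leq1$ on all small discs. If $\nu(a)=0$, there is a ruling $(E,w)$ such that $a\equiv w$ or $a\equiv b$ with $b\in E$. In particular, $L(a^{1/p})$ is then ruled.
\item[(b)] Let $(E,w)$ be split, and suppose $a\equiv f(w)$, where $f$ has slope $\mu\geq2$ on small discs. Then $p\mid\mu$, and $a\sim g(w)$ for some $g\in KT+E[T^p]$ of degree $\mu$.
\item[(c)] If $\nu(a)>0$, the situation of (b) occurs with $\mu=\nu(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f$ has slope $\mu$ with $2\leq\mu<p$, then $f'$ has exactly $\mu-1$ zeros in the closed disc. They are roots of a polynomial of degree $<p$, so they lie in $E$ and are avoided by all small discs. On those discs the slope is $<p$ by (D1), hence $\leq1$.

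Now let $f=\sum f_jy^j$ have slope $\mu\leq1$. After subtracting a $p$-th power, $|f_j|<[f]$ for all $j>\mu$. If $\mu=1$, then $E[f]$ is dense in $E\langle y\rangle$. If $\mu=0$, then $f\equiv\tau(f_0)$ by Lemma~\ref{L:basis}(c), and we replace $E$ by $\tau(E)$. This proves (a).

For (b), by (D1) and (D2) we may discard the terms of degree $>\mu$ on a small disc. Applying (D2) to $f'$ gives $c\in K$ and $\kappa<1$ such that, on all small discs, the monomials of $f-cT$ of degree prime to $p$ have weight at most $\kappa[f]$. So these too may be discarded. The slope is still $\mu$, which forces $p\mid\mu$.

For (c), put $\nu=\nu(a)$ and represent $a$ by a function $f$ of slope $<\nu+p$. By (D1), on a small disc we have $f=g+h$ with $\deg g<\nu+p$ and $[h]<[f]_\eta=[g]_\eta$. Suppose the ruling has a first jump $d$. Then $\deg g<\nu d$, so by Lemma~\ref{L:jump}(c), $f$ has slope $<\nu$ in $A_\rho$ for $\rho$ close to $\pi$. This contradicts the definition of $\nu$, so the ruling is split. The slope on small discs lies in $[\nu,\nu+p)$, and equals $\nu$ by (b).
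\end{proof}

The next lemma allows us to change the direction of a ruling.

\begin{lemma}\label{L:two}
Let $L$ be ruled, let $a\in L\setminus L^p$ be the image of $f$ under a chart $E\langle y_1,y_2\rangle\to L$, and let $N$ be a positive multiple of $p$. Then $\nu(a)<N$ in each of the following cases:
\begin{enumerate}
\item[(a)] $f$ has a dominant monomial of total degree $<N$;
\item[(b)] $p=N=2$ and $y_1y_2$ is the only dominant monomial.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale so that $[f]=1$. In case (a), choose $\lambda<1$ exceeding $|y_1|_L$, $|y_2|_L$, and the weights of all nondominant monomials. Write $f^\flat$ for the sum of the terms $f_Jy^J$ with $|J|<N$ and $p\nmid J$.

We first arrange that $|f^\flat|>\lambda$. If this fails, let $y^J$ be a dominant monomial of least degree; then $p\mid J$ and $|J|+1<N$. Apply Lemma~\ref{L:basis} with $b=f_J$, $g_1=\epsilon y_1$, and $g_i=0$ for $i>1$, where $\epsilon\in K$ and $\lambda<|\epsilon|<C^{-p}$. Write $\partial_i$ for the $i$-th Hasse derivative in $t_1$. The coefficient of $y^Jy_1$ in $\tau f$ is
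\[
\sum_{i\geq0}\epsilon^i\partial_i\bigl(f_{J+(1-i,0)}\bigr).
\]
The term $i=1$ has absolute value at least $|\epsilon|$. Since $\partial_i$ kills $p$-th powers when $p\nmid i$, every other term is bounded by the weight of a nondominant monomial. So we may replace $f$ by $\tau f$ and compose the chart with $\tau^{-1}$.

Normalize $f^\flat$ by a constant, reduce it to the residue field, and let $H$ be its lowest homogeneous part, of degree $\mu$. Put $\phi=c_1y_1+c_2y_1^2$, where $c_1,c_2\in K$ are integral with general residues. Put $j=\mu$ if $p\nmid\mu$, and $j=\mu+1$ otherwise; then $j<N$ and $p\nmid j$. The coefficient of $y_1^j$ in $f^\flat(y_1,\phi)$ has absolute value $|f^\flat|$. For $p\nmid\mu$ this holds because $H\neq0$, and for $p\mid\mu$ because $\partial H/\partial y_2\neq0$. The other terms of $f$ do not contribute to this coefficient.

Put $z=y_2-\phi$, and let $E^\sharp$ be the closure of $E[z]$ in $L$. Since $|z|_L<\lambda$, the image of $f$ in the chart $E^\sharp\langle y_1\rangle$ has weight $>\lambda$ in degree $j$, and weight $\leq1$ in all degrees. On a concentric disc whose radius lies between $|y_1|_L$ and $\lambda$, its slope is at most $j$. This proves (a).

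In case (b), subtract a $p$-th power so that all coefficients other than $f_{11}$ have absolute value $<1$. By Hensel's lemma, the two partial derivatives have a common zero in the open bidisc over $E$. Moving it to the origin gives $f=f_{00}+f_{11}y_1y_2+g$, where $|g|<1$ and $g$ has order $\geq2$. Choose $\gamma\in K$ with $|\gamma|=\max|y_i|_L$, and write $y_i=\gamma(c_i+y_i')$ with $c_i\in K$ and $|y_i'|_L<1$. Then $\max|c_i|=1$. In the chart $E\langle y_1',y_2'\rangle$, all nonconstant monomials have weight at most $|\gamma|^2$, and some linear monomial has exactly this weight. So (a) applies.
\end{proof}

Finally we record a consequence of B\'ezout's theorem.

\begin{lemma}\label{L:bezout}
Let $K_1$ be an algebraically closed valued field of characteristic $p$, and give $K_1[U]$ a Gauss norm of any positive radius. Fix $0\neq\vartheta\in K_1[U]$, $\ell\geq1$, and $m\geq0$. Let $N$ map polynomials $\chi$ of degree $\leq m$ to polynomials of degree $<\ell(m+1)$. Suppose that each coefficient of $N(\chi)-\vartheta\chi^\ell$ is a polynomial of total degree $<\ell$ in the coefficients of $\chi$, with exponents allowed in $\ZZ[1/p]_{\geq0}$. Then for some $\chi$, no $\delta\in K_1[U]$ satisfies
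\begin{equation}\label{eq:approx}
|N(\chi)-\vartheta\delta^\ell|<|\vartheta\delta^\ell|.
\end{equation}
\end{lemma}
\begin{proof}
Let $\ord$ denote the largest degree of a term of maximal norm; it is additive on products. For $0\leq i\leq m$, let $N_i(\chi)$ be the coefficient of $N(\chi)$ in degree $\ord\vartheta+\ell i$. The parts of degree $\ell$ of the $N_i$ have no common zero $\chi\neq0$, as one sees by taking $i=\ord\chi$. After clearing the denominators of the exponents by Frobenius, B\'ezout's theorem gives a common zero $\chi$ of the $N_i$. If \eqref{eq:approx} held, we would have $\ord N(\chi)=\ord\vartheta+\ell i$ with $i=\ord\delta$. The degree bound forces $i\leq m$, which contradicts $N_i(\chi)=0$.
\end{proof}

\section{Proofs and remarks}

We keep the conventions of the previous section until Proposition~\ref{P:generated} has been proved. Our first goal is to show that $\nu$ vanishes in dimensions up to $3$. This suffices because of the following reduction, which is due to Temkin.

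\begin{lemma}\label{L:reduction}
Let $n\geq1$. If $\nu$ vanishes identically on every ruled field of dimension $n$, then every field of dimension $n$ is ruled.
\end{lemma}
\begin{proof}
We use the following theorem \cite[\S 3.2]{temkin-insep}. Let $k$ be a complete nontrivially valued field of characteristic $p$, and let $x$ be a point of type 1 or 4 on a smooth $k$-analytic curve. Then there is a finite purely inseparable extension $l/k$ such that, after base change to $l$, the point over $x$ lies in an analytic domain isomorphic to a closed disc over a finite extension of $l$.

Let $L$ be finite over $L_0=\widehat{K(t_1,\dots,t_n)}$, and let $L_s$ be the separable closure of $L_0$ in $L$. Then $L_s$ is the completed residue field of such a point $x$ over $k=\widehat{K(t_1,\dots,t_{n-1})}$. Hence $L_sl$ is ruled, and so is $(L_sl)^q\subseteq L$ for $q$ a large power of $p$. The field $L$ is obtained from $(L_sl)^q$ by successively adjoining $p$-th roots, so Lemma~\ref{L:normal}(a) applies.
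\end{proof}

For a field $\widehat{K(u)}$ of dimension $1$, we use the following notation. Let $K_1$ be its completed algebraic closure, put $r_u=\dist(u,K)=[u]$, and give $K_1[U]$ the Gauss norm of radius $r_u$. For $h\in K[u]$, put $h^*=h(u+U)\in K_1[U]$. Factoring $h$ shows that $|h^*|=|h|$.

\begin{prop}\label{P:two}
Let $(E,w)$ be a split ruling of a field of dimension $n\leq2$. Then every $f\in E[T]$ with $f(w)$ not a $p$-th power has slope $\leq1$ on small discs. Consequently, all fields of dimension $1$ or $2$ are ruled.
\end{prop}
\begin{proof}
For each $n$, the second assertion follows from the first by Lemmas~\ref{L:normal}(c) and~\ref{L:reduction}. Suppose that the slope on small discs is $\mu\geq2$. By Lemma~\ref{L:normal}(b), we may assume $\deg f=\mu$, and $p\mid\mu$. By \eqref{eq:top}, the leading coefficient $t$ is not a $p$-th power. This is impossible for $n=1$.

Let $n=2$. By the case $n=1$, we have $E=\widehat{K(u)}$, and $t\sim u$ after rescaling $u$. Subtract $(t-u)(T-\phi)^\mu$ from $f$, with $\phi$ near $w$, and approximate the other coefficients. We may then assume $f\in K[u][T]$ and $t=u$. For $\chi\in K_1[U]$, let $N(\chi)$ be obtained from $f^*(\chi)$ by deleting the terms whose degree in $U$ is divisible by $p$. For large $m$, the hypotheses of Lemma~\ref{L:bezout} hold with $\vartheta=U$ and $\ell=\mu$.

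Let $\chi$ be arbitrary. Since the ruling is split, we can choose $\phi\in K[u]$ near $w$ with $|w-\phi|<|w-\chi(0)|$. Then $\delta=\chi-\phi^*$ satisfies $|\delta|>|w-\phi|$. In the expansion $f^*(\chi)=\sum_jf^{[j]}(\phi)^*\delta^j$, the term $j=\mu$ contributes $U\delta^\mu$ to $N(\chi)$. By \eqref{eq:top}, each other term contributes at most $\|f^{[j]}(\phi)\|_j|\delta|^j<r_u|\delta|^\mu$. Thus \eqref{eq:approx} is solvable for every $\chi$, a contradiction.
\end{proof}

In dimension $3$ we will reach a contradiction by way of the following lemma.

\begin{lemma}\label{L:small}
Let $(E,w)$ be a ruling of $L$, let $a\in L\setminus L^p$, and suppose $\nu=\nu(a)>0$. Then there do not exist a chart $A=E_1\langle y\rangle\to E$, a polynomial $f\in A[T]$ of degree $\nu$ with $f(w)\sim a$, and an additive map $b\mapsto\tilde b$ from $E_1$ to $A$, with the following properties:
\begin{enumerate}
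\item[(a)] $|\tilde b-b|\leq\kappa|b|$ for some fixed $\kappa<1$;
\item[(b)] the leading coefficient $t$ of $f$ is not a $p$-th power and has slope $<p$;
\item[(c)] for all $b\in E_1$ and $j<\nu$, the slope (if $p\mid j$) or the Weierstrass degree (if $p\nmid j$) of $f^{[j]}(\tilde b)$ is less than $\nu-j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose they exist. The conditions persist on smaller discs, so by Lemma~\ref{L:normal}(a) we may assume that $t$ has slope $m\in\{0,1\}$. Choose $\gamma\in K$ with $|y|_L<\lambda=|\gamma|<1$. Put $R_0=\inf_b|w-\tilde b|_L>0$. Choose $b\in E_1$ and $R\in|K^\times|$ such that
\[
|w-\tilde b|_L<R,\qquad\kappa R<R_0,\qquad\lambda R^\nu<R_0^\nu.
\]
Let $w'$ be the image of $w-\tilde b$ in $L$. For $x\in E_1$ with $|x|\leq R$, we have $|w'-\tilde x|_L\geq R_0>|\tilde x-x|$. Hence $\dist(w',E_1)\geq R_0$.

Consider
\[
G=f(\tilde b+W)=\sum_{j\leq\nu}f^{[j]}(\tilde b)W^j=\sum_{i\geq0}G_i(W)y^i
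\]
on the two-variable chart of $L$ given by $|y|\leq1$, $|W|\leq R$, $W\mapsto w'$. If a summand with $j<\nu$ contained a dominant monomial, then by (c) it would contain one of total degree $<\nu$, contrary to Lemma~\ref{L:two}. Hence $[G]=[t]_AR^\nu$.

Let $E^\sharp$ be the closure of $E_1[w']$, and compute norms of the $G_i\in E_1[W]$ using the limit $\eta$ for the ruling $(E_1,w')$. We have $\|G_i\|_i\leq[t]_AR^\nu$ for all $i$. The coefficient of $W^\nu$ in $G_m$ is the dominant coefficient of $t$, and it is unchanged by translating $W$. So $\|G_m\|_m\geq[t]_AR_0^\nu$, and therefore
\begin{equation}\label{eq:gap}
\sup_{i>m}\|G_i\|_i\lambda^i<\|G_m\|_m\lambda^m.
\end{equation}
If $(E_1,w')$ is split, then by (D2) the image of $G$ in the chart $E^\sharp\langle y/\gamma\rangle$ has slope at most $1$. This contradicts $\nu>0$.

Otherwise, let $d\geq p$ be the first jump, and let $E_2\langle z\rangle$ be the chart $A_\rho$ of $E^\sharp$ given by Lemma~\ref{L:jump}. By part (c) of that lemma, \eqref{eq:gap} remains true for the norms of $A_\rho$ when $\rho$ is close to $\pi$. So in the chart $E_2\langle z,y/\gamma\rangle$ of $L$, the dominant monomials of $G$ come from $G_0$ and $G_1y$. As $\deg G_i\leq\nu$, the same lemma shows that $G_0$ has slope $<\nu$ and $G_1$ has Weierstrass degree $\leq\nu/p$. Now $\nu/p+1<\nu$ unless $p=\nu=2$, and in that case the dominant monomials are among $1,z,y,yz$. In either case Lemma~\ref{L:two} gives a contradiction.
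\end{proof}

\begin{prop}\label{P:split}
Let $L$ be ruled, suppose $\nu=\nu(a)>0$, and let $(E,w)$ be a ruling as in Lemma~\ref{L:normal}(c). If $E$ is ruled, then $E$ has a split ruling.
\end{prop}
\begin{proof}
Suppose not. We have $a\sim f(w)$, where $f\in E[T]$ has degree $\nu$ and leading coefficient $t\notin E^p$. By Lemma~\ref{L:normal}(c) applied to $E$, we have $\nu(t)=0$. So after changing $t$ by a $p$-th power, there is a ruling $(E',v)$ of $E$ with $t=v$ or $t\in E'$. We may assume that the other coefficients of $f$ lie in $E'[v]$.

By Lemma~\ref{L:jump}(d), this ruling has infinitely many jumps. Choose a jump $d$ exceeding the degrees in $v$ of all coefficients of $f$. Take $A=A_\rho$ and $\tilde b\in E'[v]$ as in Lemma~\ref{L:jump}. For $j<\nu$, the nonleading terms of $f$ contribute degree at most $(\nu-j)(d-1)$ to $f^{[j]}(\tilde b)$. The leading term contributes $\binom{\nu}{j}t\tilde b^{\nu-j}$, which has degree at most $1+(\nu-j)(d-1)$ and vanishes for $j=\nu-1$. Hence
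\[
\deg f^{[j]}(\tilde b)<(\nu-j)d.
\]
By Lemma~\ref{L:jump}(b,c), all the conditions of Lemma~\ref{L:small} hold, a contradiction.
\end{proof}

\begin{prop}\label{P:three}
If $L$ is ruled of dimension $3$, then $\nu(a)=0$ for all $a\in L\setminus L^p$.
\end{prop}
\begin{proof}
Suppose $\nu=\nu(a)>0$, and put $M=[a]_L$. By Lemma~\ref{L:normal}, there is a split ruling $(E,w)$, of radius $r$, with $a\sim f(w)$, where $f=cT+\sum_{p\mid j}f_jT^j$ has degree $\nu$ and $c\in K$. By Propositions~\ref{P:two} and~\ref{P:split}, $E$ has a split ruling $(\widehat{K(u)},v)$; let $r_v$ be its radius. We freely translate $u$, $v$, $w$ by elements of $K$, $K[u]$, $K[u,v]$, respectively.

\smallskip\noindent\emph{Step 1: making $f$ additive.}
Let $E_1$ and $L_1$ be the closures of $K_1[v]$ and $K_1[v,w]$. Since both rulings are split, the absolute values on $K_1[v]$ and $E_1[w]$ are limits of Gauss norms of radii at least $r_v$ and $r$. Thus $v,w$ remain $p$-independent, and $(E_1,w)$ is a split ruling of a field of dimension $2$ over $K_1$.

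Apply Proposition~\ref{P:two} over $K_1$. On small discs over $E_1$, either $f$ has slope $\leq1$, or $[f]$ tends to $0$. In both cases (D1) and (D2) show that, after translating $w$,
\[
[f_j]_{E_1}|w|^j<M\qquad(j>0,\ p\mid j).
\]
We may assume $f_j\in K[u,v]$. By (D2), after translating $v$, the terms of $f_jw^j$ whose degree in $v$ is prime to $p$ have absolute value $<M$ for these $j$. Discarding them gives
\[
a\sim h=s+cw+g,\qquad s\in K[u,v],\quad g\in K[u,v^p,w^p].
\]
Translations preserve this shape. They also leave unchanged the polynomial $G=\partial g/\partial u$ and its Hasse derivatives $G^{[j]}$ in $w$.

Choose discs for $w$, then $v$, then $u$, and translate their centers to $0$; let $R$ and $\rho$ be the radii of the first and the last. By (D2), the resulting Gauss norm on $K[u,v,w]$ approximates the absolute value of $L$ as closely as we like on any given finite set. So there are $\gamma_j\in K$ and $\kappa<1$ such that, for suitable discs,
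\[
|G^{[j]}-\gamma_j|\leq\kappa|\gamma_j|\quad(j>0),\qquad\kappa[h]<M.
\]
Write $g=\sum g_jw^j$, and let $j>0$ be divisible by $p$. Since $\partial g_j/\partial u=G^{[j]}|_{w=0}$, we have $|\gamma_j|\rho R^j\leq[h]$ and $[(g_j-\gamma_ju)w^j]\leq\kappa[h]$. Thus we may replace $g_j$ by $\gamma_ju$. If $j$ is not a power of $p$, choose $0<i<j$ with $p\nmid\binom ji$. The coefficient of $w^{j-i}$ in $G^{[i]}$ shows that $|\gamma_j|R^{j-i}\leq\kappa|\gamma_i|$, so we may discard $\gamma_juw^j$. Absorbing $g_0$ into $s$, we obtain
\begin{equation}\label{eq:additive}
a\sim s(u,v)+\Psi(w),\qquad\Psi(T)=cT+u\sum_{j=p,p^2,\dots}\gamma_jT^j,\qquad\deg\Psi\leq\nu.
\end{equation}
The polynomial $s+\Psi(T)$ has slope $\nu$ on every disc, by the definition of $\nu$. Hence $\nu$ is a power of $p$, and
\begin{equation}\label{eq:sizes}
|c|r\leq M,\qquad|\gamma_j|r_ur^j\leq M,\qquad|\gamma_\nu|r_ur^\nu=M.
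\end{equation}

Choose $s$ in \eqref{eq:additive}, allowing translations of $w$, so that $\mu=\deg_vs$ is minimal. If $\mu<\nu$, then we contradict Lemma~\ref{L:small} by taking for $A$ any disc of $(\widehat{K(u)},v)$ and putting $\tilde b=b$. So $\mu\geq\nu$.

\smallskip\noindent\emph{Step 2: a normal form.}
Give $S=K_1[U,V]$ the Gauss norm with radii $r_u,r_v$. Let $\Psi_1$ be $\Psi$ with $u$ replaced by $U$, and consider the additive group $Z=S^p+\Psi_1(S)$. Call an exponent $(i,j)$, or a term $\xi U^iV^j$, \emph{reduced} if $(i,j)$ is congruent neither to $(0,0)$ modulo $p$ nor to $(1,0)$ modulo $\nu$.

A nonreduced term $x$ is either a $p$-th power or of the form $\gamma_\nu U\psi^\nu$ for a term $\psi$. If $\psi$ is constant, then $x\in Z$ because $K_1$ is algebraically closed. Otherwise we can replace $x$ by $x-\Psi_1(\psi)$, which has smaller degree. So each element of $S$ is congruent modulo $Z$ to a sum of reduced terms. This sum is unique: for nonconstant $\psi\in S$, the leading monomial of $U\psi^\nu$ survives in every element of $\Psi_1(\psi)+S^p$, and for constant $\psi$ these elements have no reduced terms. We obtain an additive map $\NF\colon S\to S$ with kernel $Z$.

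Let $x=\xi U^iV^j$ be nonreduced. The procedure just described and \eqref{eq:sizes} give
\begin{equation}\label{eq:NF}
|\NF(x)|\leq M\max(1,|x|/M)^{1/p},\quad\deg_U\NF(x)\leq1+i/p,\quad\deg_V\NF(x)\leq j/p.
\end{equation}
Moreover, the coefficients of $\NF(x)$ are fixed linear combinations of $\xi^{1/p},\xi^{1/p^2},\dots$.

For $\chi\in K_1[U]$, put $\calN(\chi)=\NF(s(u+U,\chi+V))$. We claim that for each $\lambda>1$,
\begin{equation}\label{eq:near}
|\calN(\phi^*)|\leq\lambda M\qquad\text{for all $\phi\in K[u]$ near $v$.}
\end{equation}
Indeed, by \eqref{eq:top} there are $\psi,h_1\in K[u,v]$ such that $h_2=s+\Psi(\psi)-h_1^p$ has absolute value $<\lambda M$ in $E$. By (D2), $h_2(u+U,\phi^*+V)$ has norm $<\lambda M$ for $\phi$ near $v$. Its normal form is $\calN(\phi^*)$, so \eqref{eq:NF} gives the claim.

\smallskip\noindent\emph{Step 3: the leading coefficient.}
Let $\theta\in K[u]$ be the coefficient of $v^\mu$ in $s$. The coefficient of $V^\mu$ in any $\calN(\chi)$ is
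\[
\vartheta=\sum_{(i,\mu)\text{ reduced}}\theta^{[i]}(u)U^i,
\]
so $|\vartheta|r_v^\mu\leq M$ by \eqref{eq:near}. We claim that we may assume
\begin{equation}\label{eq:theta}
\deg\vartheta<\nu,\qquad|\vartheta|r_v^\mu=M.
\end{equation}
Expand $\theta v^\mu$ into terms $\theta^{[i]}(u_0)(u-u_0)^iv^\mu$, where $u_0\in K$ is near $u$, so that $|\theta^{[i]}(u_0)|=|\theta^{[i]}(u)|$. Two kinds of terms can be traded for terms of lower degree in $v$. If $(i,\mu)$ is not reduced, we subtract a $p$-th power and, if necessary, translate $w$. If $|\theta^{[i]}(u)|r_u^ir_v^\mu<M$, we subtract $\theta^{[i]}(u_0)(u-u_0)^i(v-\phi)^\mu$ with $\phi$ near $v$.

All reduced terms with $i\geq\nu$ are of the second kind. To see this, let $i_0$ be the remainder of $i$ modulo $\nu$. Then $(i_0,\mu)$ is reduced and $p\nmid\binom{i}{i_0}$. Applying (D2) to $\theta^{[i_0]}$ gives $|\theta^{[i]}(u)|r_u^{i-i_0}\leq\kappa'|\theta^{[i_0]}(u)|$ for some $\kappa'<1$, as required. After all these trades some term remains, by the minimality of $\mu$. The remaining term of highest degree gives $|\vartheta|r_v^\mu\geq M$ for the new $s$, and \eqref{eq:near} applies to the new $s$ as well. This proves \eqref{eq:theta}.

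\smallskip\noindent\emph{Step 4: the contradiction.}
Write $\mu=\ell+\mu_0$ with $\nu\mid\ell$ and $0\leq\mu_0<\nu$. Then $\ell\geq\nu$, $p\ell>\mu$, and $\binom{\mu}{\mu_0}=1$ in $K$. Let $N(\chi)$ be the coefficient of $V^{\mu_0}$ in $\calN(\chi)$, and let $\deg\chi\leq m$.

The reduced terms of $s(u+U,\chi+V)$ contribute $\vartheta\chi^\ell$ to $N(\chi)$, plus terms of degree $<\ell$ in $\chi$ and of degree at most $(\ell-1)m+\deg_us$ in $U$. The nonreduced terms contribute degree at most $\mu/p<\ell$ in $\chi$, and degree at most $1+(\mu m+\deg_us)/p$ in $U$. Since $\deg\vartheta<\ell$, the hypotheses of Lemma~\ref{L:bezout} hold for large $m$.

Let $\chi$ be arbitrary. Since $(\widehat{K(u)},v)$ is split, we can choose $\lambda$ with $1<\lambda<|v-\chi(0)|/r_v$. Take $\phi\in K[u]$ near $v$, and put $\delta=\chi-\phi^*$ and $D=|\delta|/r_v$, so that $D>\lambda$. The group $Z$ is stable under $V\mapsto V+\delta$. Hence $\calN(\chi)$ is the normal form of $\calN(\phi^*)(U,V+\delta)$.

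By \eqref{eq:near}, this last polynomial has norm at most $\lambda MD^\mu$. Its part of degree $\mu_0$ in $V$ consists of $\vartheta\delta^\ell V^{\mu_0}$, which is reduced and has norm $MD^\ell$, and of terms of norm at most $\lambda MD^{\ell-1}<MD^\ell$. By \eqref{eq:NF}, the normal forms of all its nonreduced terms have norm at most $M(\lambda D^\mu)^{1/p}<MD^\ell$. Thus \eqref{eq:approx} is solvable for every $\chi$, which contradicts Lemma~\ref{L:bezout}.
\end{proof}

\begin{prop}\label{P:generated}
Every field of dimension $n\leq3$ has the form $\widehat{K(u_1,\dots,u_n)}$.
\end{prop}
\begin{proof}
By Propositions~\ref{P:two} and~\ref{P:three} and Lemma~\ref{L:reduction}, every field of dimension $1$, $2$ or $3$ is ruled. Now use induction on $n$.
\end{proof}

We now return to function fields, and no longer assume that $K$ is complete. If $F/K$ is as in Question~\ref{Q:main} with $n\geq1$, then $K$ is nontrivially valued.

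\begin{prop}\label{P:thin}
Let $F/K$ be as in Question~\ref{Q:main}, of characteristic $p$, and put $L=\widehat F$. If $[L:L^p]<p^n$, then $F/K$ is henselian rational.
\end{prop}
\begin{proof}
Let $x_1,\dots,x_n$ be a separating transcendence basis. It generates $L$ over $L^p$, and after renumbering so do $x_1,\dots,x_{n-1}$. Put $F_0=K(x_1,\dots,x_{n-1})$ and $L_0=\widehat{F_0(x_n)}$. As $L/L_0$ is finite separable, we have $\Omega_{L_0/\widehat{F_0}}=0$. For an extension of complete valued fields which is topologically generated by one element, \cite[Lemma~2.4(b)]{kedlaya-temkin} states that the completed module of differentials vanishes if and only if the separable closure of the base field in the extension is dense. Together with Krasner's lemma, this shows that the separable closure $F_\infty$ of $F_0$ in $L$ is dense.

It follows that $F\subseteq F_\infty(x_n)^h$, so $F^h=F_0(\theta,x_n)^h$ for some $\theta\in F_\infty$. Put $s_i=x_i$ for $i<n$, and $s_n=\theta+\epsilon x_n$ with $\epsilon\in K^\times$ small. By Krasner's lemma $\theta\in F_0(s_n)^h$, and so $F^h=K(s_1,\dots,s_n)^h$.

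It remains to move the $s_i$ into $F$. For an isometric $K$-embedding $\iota\colon F^h\to\overline L$, put $d(\iota)=\max_i|\iota s_i-s_i|$. For each $f\in F^h$ we have $|\iota f-f|=O(d(\iota))$. This is clear for rational functions of the $s_i$. For general $f$, approximation by rational functions shows that $\iota f$ is close to $f$ when $d(\iota)$ is small, and the estimate then follows from the separable minimal polynomial of $f$. Let $\Lambda(f)$ be the least constant which satisfies $|\iota f-f|\leq\Lambda(f)d(\iota)$ for all $\iota$ and bounds every $|\partial f/\partial s_i|$. For $\varepsilon>0$, the function $\max(|f|,\varepsilon\Lambda(f))$ is a submultiplicative norm. On any given finite set, it equals $|f|$ for small $\varepsilon$.

Let $Q\in F[X]$ be the minimal polynomial of $s_i$. Take $z_0\in F$ close to $s_i$, and put $z_{k+1}=z_k-Q(z_k)/Q'(z_0)$. Then $z_{k+1}-s_i=(z_k-s_i)H(z_k-s_i)$ for a fixed polynomial $H=\sum H_jX^j$ over $F^h$ with $|H_j||z_0-s_i|^j<1$ for all $j$. So $z_k\to s_i$ in the above norm when $\varepsilon$ is small. We obtain $t_i\in F$ with $\Lambda(t_i-s_i)<1$.

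The Jacobian matrix of the $t_i$ is invertible, so they form a separating transcendence basis. Any embedding $\iota$ of $F^h$ over $K(t_1,\dots,t_n)^h$ is isometric and satisfies $d(\iota)\leq\max_i\Lambda(t_i-s_i)\,d(\iota)$, so it is the identity. Therefore $F^h=K(t_1,\dots,t_n)^h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Proposition~\ref{P:thin}, we may assume that $L=\widehat F$ has dimension $n$ over $\widehat K$. By Proposition~\ref{P:generated}, $L$ is topologically generated by elements $u_1,\dots,u_n$, which we scale to have absolute value $1$. They form a $p$-basis of $L$. Choose $t_i\in F$ close to $u_i$. By Lemma~\ref{L:basis}(b) with $k=0$, some isometric automorphism of $L$ carries each $u_i$ to $t_i$. Hence $K(t_1,\dots,t_n)$ is dense in $L$, and the $t_i$ are $p$-independent in $L$. They are then a separating transcendence basis of $F/K$, so $F$ lies in the separable closure of $K(t_1,\dots,t_n)$ in its completion.
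\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:base}]
The extension $F\overline k/\overline k$ is immediate. By Theorem~\ref{T:main}, it has a transcendence basis $t_1,\dots,t_n$ with $F\subseteq\overline k(t_1,\dots,t_n)^h$. Henselization commutes with filtered unions and $F/k$ is finitely generated, so we may replace $\overline k$ by a large finite extension of $k$.
\end{proof}

\begin{remark}
Lemma~\ref{L:small} and Propositions~\ref{P:split} and~\ref{P:thin} hold in all dimensions. To answer Question~\ref{Q:main} in characteristic $p$ for every $n$, it would therefore suffice to rule out $\nu(a)>0$ when the field $E$ of Lemma~\ref{L:normal}(c) has a split ruling. Our argument in that case uses the fact that the base of this second ruling has dimension $1$, and we do not know how to remove this restriction.
\end{remark}

\end{document}
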